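\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\nuh}{\operatorname{Nuh}}
\newcommand{\reg}{\operatorname{Reg}}
\newcommand{\mass}{\operatorname{Mass}}
\newcommand{\rot}{\operatorname{Rot}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\D}{\mathcal D}
\newcommand{\J}{\mathcal J}
\newcommand{\U}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}

\title[Zero exponents in H\"older topologies]{Genericity of zero Lyapunov exponents in H\"older topologies}
\author{Claude}
\date{Autonomous unpublished manuscript}
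\begin{document}
\begin{abstract}
For every $1<r<21/20$, a $C^r$-generic conservative diffeomorphism of a closed connected surface is either Anosov or has zero Lyapunov exponents almost everywhere. Genericity refers to the $C^r$-closure of the smooth conservative diffeomorphisms.\par
This carries the Ma\~n\'e-Bochi theorem from the $C^1$ topology into the range where Pesin theory applies, and where the opposite behavior had been conjectured. In particular, positive metric entropy of the standard map is not robust in these topologies.
\end{abstract}
\maketitle

\section{Introduction}
Consider a closed connected surface $M$ with a smooth area measure $m$ of total mass one, and a diffeomorphism $f$ that preserves $m$. By the Oseledets theorem, the limit
$$\lambda(x)=\lim_{n\to+\infty}\frac1n\log\|Df^n(x)\|$$
exists almost everywhere, and the {\em Lyapunov exponents} of $x$ are $\pm\lambda(x)$. The set $\nuh(f)=\{x:\lambda(x)>0\}$ is the {\em Pesin region}. A basic problem in smooth ergodic theory is to decide how often it has positive area.\par
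In the $C^1$ topology the answer was announced by Ma\~n\'e \cite{mane} and proved by Bochi \cite{bochi}: generically, this happens only for Anosov diffeomorphisms. After work of Bochi-Viana \cite{BV2005} and Avila-Bochi \cite{AB}, the corresponding dichotomy was obtained in dimension 3 by J. Rodriguez Hertz \cite{RH}, and in all dimensions by Avila-Crovisier-Wilkinson \cite{ACW}.\par
All these results are confined to the $C^1$ topology, because their perturbations change the derivative by a fixed amount on arbitrarily small balls. On the other hand, the theory of non-uniform hyperbolicity requires a H\"older continuous derivative. The evidence so far suggested that the generic picture changes as soon as this regularity is imposed. Viana \cite{viana} showed that over non-uniformly hyperbolic systems an open and dense set of H\"older linear cocycles has non-zero exponents, however small the H\"older exponent is. Berger and Turaev \cite{BT} showed that positive metric entropy is $C^\infty$-dense among conservative surface maps with an elliptic point. Pesin conjectured that near a conservative $C^{1+\alpha}$ diffeomorphism with non-zero exponents almost everywhere, the $C^{1+\alpha}$-generic one has a Pesin region of positive volume, see \cite{PC}.\par
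We show that, for small H\"older exponents, it is the Ma\~n\'e-Bochi picture that holds. For $1<r<2$, let $\D^r$ be the closure of $\diff^\infty_m(M)$ in $\diff^r_m(M)$. This is a separable Baire space, and it contains $\diff^s_m(M)$ for every $s>r$ \cite{zehnder}.

\begin{theorem}\label{main}
Let $1<r<21/20$. For every $f$ in a residual subset of $\D^r$, either
\begin{enumerate}
\item the Lyapunov exponents of $f$ are zero almost everywhere, or
\item $f$ is Anosov, and therefore ergodic.
\end{enumerate}
\end{theorem}

By Pesin's formula, the first alternative means that the metric entropy is zero. Homotopy classes are open, and the torus is the only surface with Anosov diffeomorphisms. So we get:

\begin{corollary}\label{cor}
Let $1<r<21/20$. If $M$ is not the torus, the generic $f\in\D^r$ has zero metric entropy. On any surface, a smooth conservative diffeomorphism that is not homotopic to an Anosov one is a $C^r$-limit of conservative $C^r$ diffeomorphisms with zero metric entropy.
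\end{corollary}

This applies to every standard map, including those with large parameter, whose entropy was recently shown to be positive \cite{openai,slijepcevic}. It also applies to Katok's Bernoulli diffeomorphism of the sphere \cite{katok1979}, so Pesin's conjecture is false in $\D^r$. We make no claim about residual subsets of the larger, non-separable space $\diff^r_m(M)$.\par
Theorem \ref{main} rests on two results. For a hyperbolic periodic orbit $O$, let $O_g$ be its continuation and $H(O)$ its homoclinic class. Let $\Lambda(O)$ be the set of points of the Pesin region that are homoclinically related to $O$, see Definition \ref{def.related}. The first result holds for all H\"older exponents.

\begin{theorem}\label{thm.notangency}
Let $1<r<2$. For a generic $f\in\D^r$ and every hyperbolic periodic orbit $O$ with $m(\Lambda(O))>0$, there is a neighborhood of $f$ in $\D^r$ in which no smooth $g$ has a homoclinic tangency associated to $O_g$.
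\end{theorem}

The second one involves no genericity.

\begin{theorem}\label{thm.tangency}
Let $1<r<21/20$, let $g\in\diff^\infty_m(M)$, and let $O$ be a hyperbolic periodic orbit of $g$. If $H(O)$ is not uniformly hyperbolic, then $g$ is a $C^r$-limit of smooth conservative diffeomorphisms with a homoclinic tangency associated to the continuation of $O$.
\end{theorem}

The number $21/20$ comes only from Theorem \ref{thm.tangency}, and we have not optimized it. Two questions remain open.

\begin{question}
Does Theorem \ref{thm.tangency} hold for all $r<2$? If so, our proof gives Theorem \ref{main} for all $1<r<2$.
\end{question}

\begin{question}
Do the dichotomies of \cite{RH,ACW} hold for some $r>1$ in dimension 3 or higher?
\end{question}

\subsection{Sketch of the proof}
A perturbation may destroy all we know about the Pesin region. In Section \ref{s.persistence} we express the information we need through upper semi-continuous functions of the diffeomorphism, in the spirit of \cite{bochi,AB}. Near a generic $f$ this information persists, with uniform constants. In particular, if $m(\Lambda(O))>0$ for $f$, the same is true for all nearby smooth maps. By Theorems \ref{thm.notangency} and \ref{thm.tangency}, these maps have a hyperbolic set of positive area, so they are Anosov.\par
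Theorem \ref{thm.notangency} is proved in Sections \ref{s.lusin} and \ref{s.notangency}. We use Ma\~n\'e's idea of sending the unstable direction to the stable one. We do it exactly, on a single small set, as in the discontinuity examples of Bocker-Viana \cite{bocker} and Butler \cite{butler} for H\"older cocycles over a shift. Near a tangency we find a square of side $\rho$, mostly filled by points whose stable and unstable directions make an angle $O(\rho)$. The two directions can be matched on most of the square by a perturbation of $C^r$-size $O(\rho^{2-r})$. Most points need a time of order $\rho^{-2}$ to come back to the square. Hence the cancellation of growth is seen on a set of definite area, which cannot happen near a generic map.\par
Theorem \ref{thm.tangency} is proved in Section \ref{s.tangency}. In the $C^1$ topology, arguments of this kind go back to Newhouse \cite{newhouse}, and one can use arbitrarily small supports. In a H\"older topology the supports must have a definite size, and a homoclinic orbit may visit them many times. We measure the lack of hyperbolicity of an orbit by a number $\G$. We find a segment of the orbit that displays this defect and whose points are $\G^{-19}$ apart. The two ends of the segment damp the effect of all the other visits. Rotations by $O(\G^{-1})$ on discs of radius $\G^{-20}$ then force the orbit to bifurcate.

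\section{Preliminaries}
We fix a Riemannian metric whose area is $m$, and a finite atlas of area-preserving charts which, together with their inverses, have bounded derivatives. We write $a\lesssim b$ if $a\le Cb$ for a constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. The dependence of the constants is specified in each section. The rotation of $\R^2$ by the angle $\theta$ is $\rot_\theta$. A {\em curve} is a $C^1$ immersion $[0,1]\to M$, and the space of curves carries the $C^1$ topology.\par
A {\em saddle} is a hyperbolic periodic orbit $O$. Its {\em homoclinic class} $H(O)$ is the closure of the set of transverse intersections of $W^s(O)$ and $W^u(O)$. A non-transverse intersection is a {\em homoclinic tangency}. For $y\in\nuh(f)$, let
$$W^s(y)=\Big\{x:\limsup_{n\to+\infty}\frac1n\log d(f^nx,f^ny)<0\Big\},$$
and define $W^u(y)$ in the same way using $f^{-1}$.

\begin{theorem}[Pesin \cite{pesin}, see {\cite[Chapters 7 and 8]{BP}}]\label{thm.pesin}
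Let $f\in\diff^r_m(M)$, $r>1$. Up to a null set, $\nuh(f)$ is a countable union of compact sets $P$, the {\em Pesin blocks}, with the following properties.
\begin{enumerate}
\item For $y\in P$, the set $W^s(y)$ is an immersed line. It contains an arc $W^s_{\rm loc}(y)$ around $y$ that depends $C^1$-continuously on $y\in P$. If $x\in W^s(y)$, then $f^nx$ is interior to $W^s_{\rm loc}(f^ny)$ for all large $n$ with $f^ny\in P$.
\item For each $\kappa<\lambda(y)$, both $d(f^nx,f^ny)$ and $\|Df^n|T_xW^s(y)\|$ are $O(e^{-\kappa n})$, uniformly in $x\in W^s_{\rm loc}(y)$.
\item The projection of $m|P$ to a transversal along these arcs is absolutely continuous. The holonomy between two transversals is absolutely continuous, and its Jacobian tends uniformly to $1$ as one transversal tends to the other in the $C^1$ topology.
\end{enumerate}
The same holds for unstable manifolds.
\end{theorem}

\begin{definition}[Ergodic homoclinic class \cite{HHTU}]\label{def.related}
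For a saddle $O$, we denote by $\Lambda(O)$ the set of $y\in\nuh(f)$ such that $W^s(y)$ has a transverse intersection with $W^u(O)$, and $W^u(y)$ has a transverse intersection with $W^s(O)$.
\end{definition}

\begin{theorem}[Katok \cite{katok1980}, see {\cite[Section 2]{BCS}}]\label{thm.katok}
Let $f\in\diff^r_m(M)$, $r>1$. Almost every point of $\nuh(f)$ belongs to $\Lambda(O)$ for one of the countably many saddles $O$. For each saddle $O$, almost every point of $\Lambda(O)$ belongs to $H(O)$.
\end{theorem}

\begin{theorem}[Bochi-Viana \cite{BV2004}, Xia \cite{xia}]\label{thm.fat}
If $g\in\diff^2_m(M)$ has a compact invariant hyperbolic set of positive measure, then $g$ is Anosov.
\end{theorem}

Finally, let $p$ be a point of a saddle $O$ of $f\in\D^r$, and let $q$ be twice its period. For $g$ close to $f$, the eigenvalues of $Dg^q(p_g)$ are $\mu_g>1$ and $\mu_g^{-1}$. There are $C^1$ parametrizations $w^u_g,w^s_g:\R\to M$ of $W^u(p_g)$ and $W^s(p_g)$, with unit speed at $0$, such that
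$$g^q(w^u_g(\tau))=w^u_g(\mu_g\tau),\qquad g^{-q}(w^s_g(\tau))=w^s_g(\mu_g\tau).$$
They are unique up to orientation, and they depend continuously on $g\in\D^r$ in the $C^1$ topology on compact sets. Indeed, the speed of $w^u_g$ at $\tau$ is the product over $k\geq1$ of the numbers $\mu_g^{-1}\|Dg^q|TW^u(p_g)\|$ evaluated at $w^u_g(\mu_g^{-k}\tau)$. This product converges uniformly because $r>1$.

\section{Generic persistence of the Pesin region}\label{s.persistence}
In this section $1<r<2$. We define the residual set, and we deduce Theorem \ref{main} from Theorems \ref{thm.notangency} and \ref{thm.tangency}. Below, $\chi>0$ is rational and $K\geq1$ is an integer.

\begin{definition}[Linked pairs]
Given $g\in\diff^1_m(M)$ and a curve $J$, let $\LL(g,J)$ be the set of pairs $(t,y)\in[0,1]\times M$ such that $x=J(t)$ satisfies:
\begin{itemize}
\item[(L1)] $d(g^nx,g^ny)\le Ke^{-\chi n}$ for all $n\geq0$;
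\item[(L2)] there is a unit vector $s\in T_xM$ with $|\sin\angle(s,J'(t))|\geq1/K$ and $|Dg^ns|\le Ke^{-2\chi n}$ for all $n\geq0$;
\item[(L3)] $d(g^nx,g^nx')\le Ke^{3\chi n}d(x,x')$ for all $n\geq0$ and all $x'\in M$.
\end{itemize}
Let $\mass(g,J)$ be the supremum of the total masses of the measures on $\LL(g,J)$ whose first marginal is at most Lebesgue measure and whose second marginal is at most $Km$.
\end{definition}

For a set $\J$ of curves, let $Y(g,\J)$ be the set of points $y$ such that for every $J\in\J$ there is $t$ with $(t,y)\in\LL(g,J)$. These objects depend on $\chi$ and $K$, and they increase with $K$. Let also $\reg_{\chi,K}(g)$ be the set of $x\in M$ such that
\begin{equation}\label{eq.reg}
|Dg^nv|\le Ke^{\chi n}\max\{|v|,|Dg^{2n}v|\}\qquad\text{for all }v\in T_xM,\ n\geq0 .
\end{equation}
For each $\chi$ and $g$ we have
\begin{equation}\label{eq.regfull}
\lim_{K\to\infty}m(\reg_{\chi,K}(g))=1 .
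\end{equation}
Indeed, if $\lambda(x)=0$ then $\|Dg^n(x)\|=O(e^{\chi n})$. If $x$ is a regular point with $\lambda(x)>0$, write $v=v^s+v^u$ in the Oseledets splitting. Then $|Dg^nv^s|\le C(x)|v|$ and $|Dg^nv^u|\le C(x)|Dg^{2n}v^u|$ for all $n\ge 0$, which gives (\ref{eq.reg}) for large $K$.\par
Conditions (L1)--(L3) are closed in $(g,t,y)$, and (\ref{eq.reg}) is closed in $(g,x)$. Taking weak limits of measures, we see that $\mass(g,J)$ is upper semi-continuous in $g$. An infimum of upper semi-continuous functions is upper semi-continuous. Hence so are the following functions of $g\in\D^r$:
$$\inf_{J\in\J}\mass(g^{\pm1},J),\qquad m\big(Y(g,\J)\cap Y(g^{-1},\J')\big),\qquad m(\reg_{\chi,K}(g)).$$
Let $\J$ and $\J'$ range over a countable basis of the space of curves, and let $\chi$ and $K$ take all their values. The set $\mathcal R\subset\D^r$ of common continuity points of these countably many functions is residual.

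\begin{lemma}\label{lem.lip}
Let $g\in\diff^1_m(M)$. Almost every $y$ has the following property. If $\kappa>\lambda(y)$ and $V$ is a set with $\sup_{x\in V}d(g^nx,g^ny)\to0$, then there is $C$ such that
$$d(g^nx,g^nx')\le Ce^{\kappa n}d(x,x')\qquad\text{for all }x\in V,\ x'\in M,\ n\geq0 .$$
\end{lemma}
\begin{proof}
Choose $N$ such that $\psi=\log\|Dg^N\|$ has integral less than $\kappa N$ for the ergodic component of $y$. The averages of $\psi$ along each of the $N$ sequences $(g^{i+kN}y)_{k\ge 0}$, $0\le i<N$, converge, and the mean of the limits is this integral. Fix $i$ for which the limit is less than $\kappa N$. For small $\eta>0$, the upper limit remains less than $\kappa N$ if we replace $\psi$ by its supremum $\psi_\eta$ over balls of radius $2\eta$.\par
Take $k_0$ such that $g^{i+kN}V$ lies within $\eta$ of $g^{i+kN}y$ for $k\geq k_0$. Put $d_k=d(g^{i+kN}x,g^{i+kN}x')$. If $k\geq k_0$ and $d_k\le\eta$, then $d_{k+1}\le\exp(\psi_\eta(g^{i+kN}y))\,d_k$. So $d_k\le Ce^{\kappa Nk}d(x,x')$ up to and including the first $k\geq k_0$ with $d_k>\eta$. From then on the right side exceeds $\eta$, and the inequality holds after multiplying $C$ by $\operatorname{diam}(M)/\eta$. The intermediate times only change the constant.
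\end{proof}

\begin{proposition}\label{prop.persistence}
Let $f\in\mathcal R$, let $O$ be a saddle with $m(\Lambda(O))>0$, and let $p\in O$. There are $\chi$, $K$, numbers $\tau^u,\tau^s\in\R$ and $l_0>0$, open sets of curves $\J^u,\J^s$, and an open neighborhood $\U$ of $f$ in $\D^r$ such that for all $g\in\U$:
\begin{enumerate}
\item $m(\Lambda(O_g))>0$;
\item $\mass(g,J)>0.99$ for $J\in\J^u$, and $\mass(g^{-1},J)>0.99$ for $J\in\J^s$;
\item for every $l\in[l_0,\mu_gl_0]$, the curves $t\mapsto w^u_g(\tau^u+lt)$ and $t\mapsto w^s_g(\tau^s+lt)$ belong to $\J^u$ and $\J^s$, respectively.
\end{enumerate}
\end{proposition}
\begin{proof}
By Theorem \ref{thm.pesin}(1) and Poincar\'e recurrence, there are a compact set $P\subset\Lambda(O)$ of positive measure and a continuous family of arcs $V^s(y)\subset W^s(y)$, $y\in P$, each of which crosses a fixed arc of $W^u(O)$ once and transversally. The arcs $V^s(y)$ are obtained from local stable manifolds of a Pesin block by shortening them and applying a fixed iterate of $f$. So they satisfy (2) and (3) of Theorem \ref{thm.pesin}. Reducing $P$, we also have such a family $V^u(y)\subset W^u(y)$ crossing an arc of $W^s(O)$, and we have $2\chi<\lambda<3\chi$ on $P$ for some rational $\chi$.\par
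By Theorem \ref{thm.pesin}(2) and Lemma \ref{lem.lip}, the exponential bounds in (L1)--(L3) hold at all $x\in V^s(y)$, with $s$ tangent to $V^s(y)$ and a constant depending on $y$. The same is true for $V^u(y)$ and $f^{-1}$. We reduce $P$ once more to make these constants uniform. For large $K$ we then have $P\subset Y(f,\J)\cap Y(f^{-1},\J')$, where $\J$ and $\J'$ are small basic neighborhoods of the two fixed arcs.\par
Let $g$ be close to $f$. Then $\J$ contains an arc of $W^u(O_g)$ and $\J'$ contains an arc of $W^s(O_g)$. Since $f\in\mathcal R$, the set $Y(g,\J)\cap Y(g^{-1},\J')$ has positive measure. Let $y$ be a typical point of this set, and let $x\in W^u(O_g)$ be linked to it. Area preservation and (L2) give $\|Dg^n(x)\|\geq e^{2\chi n}/K$. By (L1) and Lemma \ref{lem.lip}, this forces $\lambda(y)>0$, and we have $x\in W^s(y)$. At most one direction at $x$ is contracted to zero, so the vector $s$ of (L2) is tangent to $W^s(y)$. Thus $W^s(y)$ meets $W^u(O_g)$ transversally. The same argument for $g^{-1}$ gives $y\in\Lambda(O_g)$, and proves (1).\par
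For the remaining items we treat the unstable curves; the stable ones are symmetric. Applying an iterate of $f$ and increasing $K$, we may assume that the fixed arc lies in $W^u(p)$. Define $\Pi:P\to\R$ by requiring that $w^u_f(\Pi(y))$ be the crossing point of $V^s(y)$. The measure $\Pi_*(m|P)$ has a density $\varrho$. Choose $K_1$ such that $E=\{\varrho\geq1/K_1\}$ has positive length. The measure
$$\nu=\Big(\frac{1_E}{\varrho}\circ\Pi\Big)\,m|P$$
is at most $K_1m$, and it projects to Lebesgue measure on $E$. Let $\tau^u$ be a density point of $E$. Take $l_0$ so small that $E$ has relative length greater than $0.999$ in $[\tau^u,\tau^u+l]$ for all $l\le2\mu_fl_0$.\par
Let $l\in[l_0,2\mu_fl_0]$, and let $J$ be close to the curve $t\mapsto w^u_f(\tau^u+lt)$. If $\Pi(y)-\tau^u\in[0.001\,l,0.999\,l]$, then $V^s(y)$ crosses $J$ at a point $J(t(y))$. Restrict $\nu/l$ to these $y$ and push it forward by $y\mapsto(t(y),y)$. We get a measure on $\LL(f,J)$ of mass at least $0.997$. By Theorem \ref{thm.pesin}(3), its first marginal is at most $1.001$ times Lebesgue measure. Hence $\mass(f,J)\geq0.995$, provided $K\geq K_1/l_0$.\par
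Cover the compact family of curves indexed by $l$ with finitely many basic open sets on which this bound holds, and let $\J^u$ be their union. Item (2) follows because $f\in\mathcal R$, and item (3) follows from the continuity of $w^u_g$ and $\mu_g$.
\end{proof}

In Section \ref{s.notangency} we prove Theorem \ref{thm.notangency} for all $f\in\mathcal R$.

\begin{proof}[Proof of Theorem \ref{main}]
The set $\mathcal A\subset\D^r$ of Anosov diffeomorphisms is open, so $\mathcal R\setminus\partial\mathcal A$ is residual. Let $f$ belong to this set, with $m(\nuh(f))>0$. By Theorem \ref{thm.katok} there is a saddle $O$ with $m(\Lambda(O))>0$. By Theorems \ref{thm.notangency} and \ref{thm.tangency}, $H(O_g)$ is uniformly hyperbolic for every smooth $g$ close to $f$. It has positive measure by Proposition \ref{prop.persistence}(1) and Theorem \ref{thm.katok}. So $g$ is Anosov, by Theorem \ref{thm.fat}. Smooth maps are dense in $\D^r$, hence $f\in\overline{\mathcal A}\setminus\partial\mathcal A=\mathcal A$.
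\end{proof}

\section{Diffeomorphisms matching two direction fields}\label{s.lusin}
The next lemma is a conservative variant of the Lusin-type theorems for gradients of Alberti \cite{alberti} and Balogh \cite{balogh}. In this section constants depend only on $r$ and $L$.

\begin{lemma}\label{lem.lusin}
Let $1<r<2$ and $L>0$. Let $Z\subset\R^2$ be a closed square of sufficiently small side $\rho$, and let $\alpha,\beta:Z\to[-L\rho,L\rho]$ be $L$-Lipschitz. There are a diffeomorphism $h$ and a compact set $X\subset Z$ of area at least $0.99\rho^2$ such that:
\begin{enumerate}
\item $h$ is a $C^r$-limit of smooth area-preserving diffeomorphisms supported in $Z$, and $\|h-\id\|_{C^r}\lesssim\rho^{2-r}$;
\item $Dh(x)=\rot_{\beta(h(x))-\alpha(x)}$ for all $x\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\eta_k=1/(400k^2)$. The only square of generation $0$ is $Z$. Cut each square of generation $k-1$ into four equal {\em cells}, and shrink each cell about its center by the factor $1-\eta_k$. This gives the squares of generation $k$, whose side is $\rho_k\asymp2^{-k}\rho$. Let $X$ be the set of points that lie in a square of every generation. Its relative area is at least $1-2\sum\eta_k>0.99$.\par
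Let $Q$ be a cell of the $k$-th step, with center $c$, and let $|\theta|\le2L\rho_{k-1}$. Take a smooth function $\phi$ supported in the interior of $Q$, equal to $1$ on $Q$ shrunk by the factor $1-\eta_k/2$, with $|D^j\phi|\lesssim(\eta_k\rho_k)^{-j}$ for $j\le3$. Let $\psi_{Q,\theta}$ be the time-$\theta$ map of the Hamiltonian flow of $\phi(x)|x-c|^2/2$. The first and second derivatives of the vector field are $O(\eta_k^{-2})$ and $O(\eta_k^{-3}\rho_k^{-1})$. For small $\rho$, the number $|\theta|\eta_k^{-2}$ is small, uniformly in $k$. Hence $\psi_{Q,\theta}$ is the rotation by $\theta$ about $c$ on the square of generation $k$ inside $Q$, and
\begin{equation}\label{eq.cell}
\|\psi_{Q,\theta}-\id\|_{C^1}\lesssim\eta_k^{-2}\rho_k,\qquad\|D^2\psi_{Q,\theta}\|_{C^0}\lesssim\eta_k^{-3}.
\end{equation}

We construct smooth maps $h_k$ with the following property. On each square $S$ of generation $k$, the map $h_k$ is a rigid motion, of angle $\gamma_S$, and the error
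$$e_S(x)=\beta(h_k(x))-\alpha(x)-\gamma_S$$
satisfies $|e_S|\le2L\rho_k$. This holds for $h_0=\id$. Given $h_{k-1}$, for each cell $Q$ with center $c$ in a square $S$ of generation $k-1$, put $h_k=h_{k-1}\circ\psi_{Q,e_S(c)}$ on $Q$. Put $h_k=h_{k-1}$ elsewhere. On the square of generation $k$ inside $Q$, the new error vanishes at $c$ and is $2L$-Lipschitz. This completes the induction.\par
Since $h_{k-1}$ is rigid on each cell, $h_k-h_{k-1}$ satisfies the bounds in (\ref{eq.cell}). By interpolation, $\|h_k-h_{k-1}\|_{C^r}\lesssim\eta_k^{-3}\rho_k^{2-r}$. The sum of these numbers is $O(\rho^{2-r})$. The limit $h$ therefore satisfies (1), and it satisfies (2) because the errors tend to zero on $X$.
\end{proof}

\section{Generic absence of tangencies in the Pesin region}\label{s.notangency}
Let $1<r<2$. We keep $f\in\mathcal R$, $O$, $p$, and all the objects given by Proposition \ref{prop.persistence}.

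\begin{proposition}\label{prop.drop}
There is $c>0$ with the following property. If $g\in\U$ is smooth and $O_g$ has a homoclinic tangency, then there are $g'_n\to g$ in $\D^r$ such that
$$\limsup_{n\to\infty}m(\reg_{\chi,K'}(g'_n))\le1-c\qquad\text{for every }K'.$$
\end{proposition}

This implies Theorem \ref{thm.notangency}. Indeed, by (\ref{eq.regfull}) there is $K'$ with $m(\reg_{\chi,K'}(f))>1-c/2$. Since $f\in\mathcal R$, this inequality holds on an open neighborhood of $f$ in $\U$. That neighborhood contains no $g$ as in the proposition.\par
We now prove the proposition. The implicit constants may depend on $g$, but not on $n$. The constant $c$ will not depend on $g$. We drop the index $g$ from $p$, $\mu$, $w^u$ and $w^s$.

\subsection{A square near the tangency}
Let $z$ be a point of tangency. Take a chart of the atlas and compose it with a rigid motion, so that $z=0$ and the common tangent is the $x_1$-axis. Let $B_0$ be a closed disc around $z$ that meets the closure of the orbit of $z$ only at $z$.\par
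By Hartman's theorem \cite{hartman}, a smooth planar saddle is $C^1$-linearizable. So there is a local $C^1$ parametrization $\Phi$ near $p$ with
$$\Phi^{-1}g^q\Phi(\tau,\sigma)=(\mu\tau,\mu^{-1}\sigma),\qquad\Phi(\tau,0)=w^u(\tau),\qquad\Phi(0,\sigma)=w^s(\sigma).$$
We take its image so small that its iterates of orders $-q,\dots,q$ miss $B_0$. Choose $N_\pm>0$ such that $g^{N_+}z$ is on the $\sigma$-axis and $g^{-N_-}z$ is on the $\tau$-axis. At $z$, the differential of the first coordinate of $\Phi^{-1}g^{N_+}$ is $a\,dx_2$, and that of the second coordinate of $\Phi^{-1}g^{-N_-}$ is $b\,dx_2$, with $ab\ne0$.\par
Choose $n_0\in\Z$ and $l\in[l_0,\mu l_0]$ with $l\mu^{-n_0}/|b|=l_0/|a|$. For large $n$ put $\rho=l_0\mu^{-n}/|a|$, and define
\begin{align*}
Z&=\{0\le x_1\le\rho,\quad a\mu^nx_2\in[\tau^u,\tau^u+l_0]\},\\
Z^-&=\{0\le x_1\le\rho,\quad b\mu^{n+n_0}x_2\in[\tau^s,\tau^s+l]\}.
\end{align*}
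Both are squares of side $\rho$, at distance $O(\rho)$ from $z$. There are smooth conservative maps $k_n$, supported in $B_0$ and tending to the identity in the $C^\infty$ topology, which are translations on a fixed smaller disc and send $Z^-$ to $Z$. Put
$$g_n=k_n\circ g,\qquad n_+=N_++qn,\qquad n_-=N_-+q(n+n_0).$$
For large $n$ we have $g_n\in\U$. Let $B$ be a disc of radius $O(\rho)$ that contains $Z$, $z$ and $k_n(z)$. The linearization gives the following facts.
\begin{itemize}
\item[(a)] There is $j_0$, independent of $n$, such that $g_n^j(B)\cap B_0=\emptyset$ for $1\le j\le n_+-j_0$. In this range $g_n^j=g^j$ on $B$.
\item[(b)] $\|Dg_n^{k-j}(g_n^jx)\|\lesssim\mu^{|k-j|/q}$ for $x\in B$ and $0\le j,k\le n_+$.
\item[(c)] Parametrize each vertical segment of $Z$ by $x_2=(\tau^u+l_0t)/(a\mu^n)$. The images of these segments under $g_n^{n_+}$ converge in the $C^1$ topology, uniformly in $x_1$, to the curve $t\mapsto w^u(\tau^u+l_0t)$. So they belong to $\J^u$ for large $n$.
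\end{itemize}
For the last $j_0$ iterates in (b) and (c) we only use that $g_n\to g$. Since $g_n^{-1}(Z)=g^{-1}(Z^-)$, the same facts hold for $g_n^{-1}$, with $n_-$ and $\J^s$ in place of $n_+$ and $\J^u$.

\subsection{Return times}
There is $C_0$, depending only on the atlas and the metric, such that the $\varepsilon$-neighborhood of $Z$ has area at most $C_0(\rho^2+\varepsilon^2)$ for all $\varepsilon>0$. Put
$$c_1=\frac1{400\,C_0K},\qquad T=\lfloor c_1\rho^{-2}\rfloor .$$
Let $G^+$ be the set of $x\in Z$ such that $g_n^jx\notin Z$ for $1\le j\le T$, and $g_n^{n_+}x$ satisfies (L2) and (L3) for $g_n$. Here $J$ is the image under $g_n^{n_+}$ of the vertical segment through $x$. Define $G^-$ in the same way with $g_n^{-1}$.

\begin{lemma}\label{lem.return}
For large $n$, the sets $G^\pm$ have area at least $0.98\rho^2$.
\end{lemma}
\begin{proof}
Let $J\in\J^u$ be the image of a vertical segment. Take a measure $\pi$ on $\LL(g_n,J)$ of mass greater than $0.99$, with marginals as in the definition of $\mass$. If $(t,y)\in\LL(g_n,J)$ and $g_n^kJ(t)\in Z$ with $k\geq 0$, then $g_n^ky$ is within $Ke^{-\chi k}$ of $Z$. The second marginal of $\pi$ is at most $Km$, and $m$ is invariant. So the pairs for which this happens for some $k\in[k_1,T]$ have $\pi$-measure at most
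$$C_0K\Big(T\rho^2+K^2\sum_{k\geq k_1}e^{-2\chi k}\Big).$$
This is less than $0.005$ for a suitable $k_1\geq1$, independent of $n$.\par
For each of the finitely many $k\in[-j_0,k_1]$, the curve $g_n^k\circ J$ converges to a fixed curve, by (c). So the set of $t$ with $g_n^kJ(t)\in Z$ has length $O(\rho)$. Earlier returns are excluded by (a). The first marginal of $\pi$ is at most Lebesgue measure, so $G^+$ has relative length at least $0.98$ in each vertical segment. The argument for $G^-$ is the same.
\end{proof}

\subsection{Stable and unstable directions}
For $x\in G^+$, let $s(x)$ be a unit vector that $Dg_n^{n_+}$ sends to the direction given by (L2). Put $\sigma_j(x)=|Dg_n^js(x)|$. By (c), $Dg_n^{n_+}$ sends the vertical unit vector to a vector tangent to $J$, of length $\asymp\mu^n$. Area preservation and the angle bound in (L2) give $\sigma_{n_+}(x)\lesssim\mu^{-n}$. Using (b) and (L2), we get
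\begin{equation}\label{eq.sigma}
\sigma_j(x)\lesssim\mu^{-j/q}\quad(0\le j\le n_+),\qquad\sigma_{n_++k}(x)\lesssim\mu^{-n}e^{-2\chi k}\quad(k\geq0).
\end{equation}
In the same way we define unit vectors $u(x)$ for $x\in G^-$, with the corresponding bounds for $g_n^{-1}$.

\begin{lemma}\label{lem.fields}
There is $L$, independent of $n$, such that the angles $\beta$ and $\alpha$ that the lines spanned by $s$ and $u$ make with the $x_1$-axis are $L$-Lipschitz on $G^+$ and $G^-$, respectively, and are bounded by $L\rho$.
\end{lemma}
\begin{proof}
For $v\in T_xM$ and $v'\in T_{x'}M$, let $\Delta(v,v')$ be the area spanned by $v$ and the parallel transport of $v'$ along a minimizing geodesic. The maps $g_n$ preserve area and are bounded in the $C^2$ topology. Hence
$$\Delta(v,v')\le\Delta(Dg_nv,Dg_nv')+C\,d(x,x')\,|v|\,|v'| .$$
(When $d(x,x')$ is not small, this follows from $\Delta(v,v')\le|v||v'|$.) Iterating, we obtain for $x,x'\in G^+$
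\begin{equation}\label{eq.angle}
\Delta(s(x),s(x'))\lesssim\sum_{j\geq0}d(g_n^jx,g_n^jx')\,\sigma_j(x)\,\sigma_j(x').
\end{equation}
By (b), the distance in the sum is $\lesssim\mu^{j/q}d(x,x')$ for $j\le n_+$. By (L3), it is $\lesssim\mu^ne^{3\chi k}d(x,x')$ for $j=n_++k$. By (\ref{eq.sigma}), the sum is $\lesssim d(x,x')$.\par
Inequality (\ref{eq.angle}) also holds for $x'=z$, with $s(z)$ horizontal. The forward orbit of $z$ is the same for $g_n$ and $g$, so $\sigma_j(z)\lesssim\mu^{-j/q}$ for all $j\geq0$. The terms with $j\le n_+$ add up to $O(\rho)$. The others add up to $O(\mu^{-2n})$, if we bound the distances by the diameter of $M$. So $|\beta|\lesssim\rho$, and the two estimates prove the claim for $\beta$. For $\alpha$ we use $g_n^{-1}$ and the point $k_n(z)$.
\end{proof}

\subsection{The perturbation}
Extend $\alpha$ and $\beta$ to $Z$ with the same bounds, and let $h$ and $X$ be given by Lemma \ref{lem.lusin}. Put $g'_n=g_n\circ h$. Then $g'_n\in\D^r$ and $g'_n\to g$. The set
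$$X_0=X\cap G^-\cap h^{-1}(G^+)$$
has area at least $0.95\rho^2$.\par
Let $x\in X_0$ and $1\le j\le T$. By the definition of $G^\pm$, near $x$ we have $(g'_n)^{-j}=g_n^{-j}$ and $(g'_n)^j=g_n^j\circ h$. Moreover, $Dh(x)u(x)$ is parallel to $s(h(x))$. Now $n_\pm=O(n)$ while $T\asymp\mu^{2n}$. So for large $n$, (\ref{eq.sigma}) and its analogue for $u$ give
$$|D(g'_n)^{\pm j}u(x)|\le e^{-3\chi j/2}\qquad\text{for }T/2<j\le T .$$
For such $j$, the vector $v=D(g'_n)^{-j}u(x)$ satisfies $|D(g'_n)^jv|=1$, while $|v|$ and $|D(g'_n)^{2j}v|$ are at most $e^{-3\chi j/2}$. Given $K'$, for large $n$ this shows that $(g'_n)^{-j}x\notin\reg_{\chi,K'}(g'_n)$.\par
The sets $(g'_n)^{-j}(X_0)$, $T/2<j\le T$, are pairwise disjoint, because points of $X_0$ do not return to $Z$ in $T$ backward iterates. Their union has area at least $0.95\rho^2T/2\geq c_1/3$. This proves Proposition \ref{prop.drop} with $c=c_1/3$. \qed

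\section{Proof of Theorem \ref{thm.tangency}}\label{s.tangency}
Let $g$, $O$ and $r$ be as in the theorem. In this section constants depend only on $g$, $O$, $r$ and the atlas, and $c$ denotes a small positive constant.\par
Let $(x_j)_{j\in\Z}$ be a transverse homoclinic orbit of $O$. For each $j$ choose a chart of the atlas that contains a ball of uniform radius around $x_j$. Points and vectors near $x_j$ are read in this chart, with its Euclidean norm. Let $A_j$ be the matrix of $Dg(x_j)$. Choose vectors $u_j$ and $s_j$ tangent to $W^u(O)$ and $W^s(O)$ at $x_j$ such that
$$A_ju_j=u_{j+1},\qquad A_js_j=s_{j+1},\qquad\det(u_j,s_j)=1,$$
reflecting some of the charts if necessary. In particular $|u_j||s_j|\geq1$. Define
$$U_j=\sum_{k\le j}|u_k|^2,\qquad S_j=\sum_{k\geq j}|s_k|^2,\qquad\G^2=\sup_jU_jS_j .$$
The same quantity governs the weighted Hardy inequality \cite{muckenhoupt} and the spectrum of canonical systems \cite{RW}.\par
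We have $|u_j||s_j|\le\G$, so the sine of the angle between $u_j$ and $s_j$ is at least $1/\G$. Also $U_j\le\G^2/|s_j|^2\le\G^2|u_j|^2$. Hence $U_{j-1}\le(1-\G^{-2})U_j$, and
$$|u_{j-n}|^2\le\G^2(1-\G^{-2})^n|u_j|^2 .$$
A symmetric estimate holds for $s_j$. If $\G$ were bounded over all transverse homoclinic orbits, these estimates would pass to the closure, and $H(O)$ would be uniformly hyperbolic. So there are orbits with arbitrarily large $\G$.\par
We assume, for a contradiction, that in some $C^r$-neighborhood of $g$ no smooth conservative map has a tangency associated to the continuation of $O$. We fix a homoclinic orbit with $\G$ very large. Since $U_jS_j\lesssim1$ for all large $|j|$, the supremum is attained. Shifting the indices and rescaling the vectors, we may assume that
$$U_0=S_0=\G .$$

\subsection{Shadowing estimates}
\begin{lemma}\label{lem.shadow}
Let $(y_j)$ be a sequence in $M$.
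\begin{enumerate}
\item If $d(y_j,x_j)\le\G^{-2}$ and $d(gy_j,y_{j+1})\le\sigma$ for all $j\in\Z$, then $d(y_j,x_j)\lesssim\G^{3/2}\sigma$ for all $j$.
\item If $(y_j)$ is an orbit of $g$ and $d(y_j,x_j)\le\G^{-2}$ for $|j-i|\le n$, then $d(y_i,x_i)\lesssim\exp(-cn\G^{-3/2})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $j$ and $l\geq0$, and consider the interval of indices $k\le j$ with $2^{-l-1}U_j<U_k\le2^{-l}U_j$. Over this interval, $\sum|u_k|^2\le2^{-l}U_j$ and $\sum|s_k|^2\le2^{l+1}\G^2/U_j$. Its cardinality is therefore at most $\sum|u_k||s_k|\le\sqrt2\,\G$. Applying the Cauchy-Schwarz inequality on each interval and summing over $l$, we get
$$\sum_{k\le j}|u_k|\lesssim(\G U_j)^{1/2},\qquad\text{and similarly}\qquad\sum_{k\geq j}|s_k|\lesssim(\G S_j)^{1/2}.$$
If $(\xi_j)$ is a bounded sequence and $e_{j+1}=\xi_{j+1}-A_j\xi_j$, then
$$\xi_j=s_j\sum_{k\le j}\det(u_k,e_k)-u_j\sum_{k>j}\det(e_k,s_k).$$
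Since $|s_j|^2U_j$ and $|u_j|^2S_j$ are at most $\G^2$, we obtain
\begin{equation}\label{eq.green}
\sup_j|\xi_j|\lesssim\G^{3/2}\sup_j|e_j| .
\end{equation}

For (1), apply this to $\xi_j=y_j-x_j$. Then $|e_{j+1}|\lesssim\sigma+\G^{-2}|\xi_j|$, and the second term is absorbed in the left side.\par
For (2), let $N\geq1$ and $|k-i|\le n-N$. Apply (\ref{eq.green}) to the sequence $\max\{0,1-|j-k|/N\}\,\xi_j$. This gives
$$|\xi_k|\lesssim\G^{3/2}(N^{-1}+\G^{-2})\max_{|j-k|\le N}|\xi_j| .$$
For a suitable $N\asymp\G^{3/2}$, it follows that $|\xi_k|$ is at most half of this maximum. We iterate this inequality $\lfloor n/N\rfloor$ times.
\end{proof}

\subsection{A segment of orbit without close returns}
Let $E_j$ be the matrix with columns $u_j,s_j$, and put $\nu_j=(|u_j|^2+|s_j|^2)^{1/2}\geq1$. Then $\|E_j^{\pm1}\|\le\nu_j$. Each of the sequences $\nu_j$, $U_j$, $S_j$ changes by a bounded factor at each step.\par
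We define two intervals of integers. The {\em core} is $I=[j_-,j_+]$. Here $j_-$ is the largest $j\le0$ with $U_{j-1}\le U_0/2$, and $j_+$ is the smallest $j\geq1$ with $S_{j+1}\le S_1/2$. Then $U_{j_-},S_{j_+}\gtrsim\G$, so that $S_{j_-},U_{j_+}\lesssim\G$. Therefore
\begin{equation}\label{eq.core}
\sum_{j_-\le j\le0}|u_j|^2\gtrsim\G,\qquad\sum_{1\le j\le j_+}|s_j|^2\gtrsim\G,\qquad\sum_{j\in I}\nu_j^2\lesssim\G .
\end{equation}
The {\em window} is $\hat I=[k_-,k_+]$. Here $k_-$ is the largest index with $U_{k_-}\le\G^{-3}$, and $k_+$ is the smallest index with $S_{k_+}\le\G^{-3}$. Then $k_-<j_-$ and $j_+<k_+$. Also $S_{k_-},U_{k_+}\lesssim\G^5$, so that
\begin{equation}\label{eq.window}
|u_{k_-}|\le\G^{-3/2},\qquad|s_{k_+}|\le\G^{-3/2},\qquad\sum_{j\in\hat I}\nu_j^2\lesssim\G^5 .
\end{equation}
Near $x_j$ we use the coordinate $\zeta_j(z)=E_j^{-1}(z-x_j)$. Put
$$D=\{|\zeta_0|\le\G^{-14}\},\qquad D'=\{|\zeta_0|\le2\G^{-14}\}.$$

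\begin{lemma}\label{lem.linear}
Let $z\in D'$. Then $d(g^jz,x_j)\lesssim\G^{-23/2}$ for all $j\in\hat I$. If moreover $\varepsilon=d(g^kz,g^kz')\le\G^{-11}$ for some $z'\in M$ and $k\in\hat I$, then
$$|\zeta_0(z)-\zeta_0(z')|\lesssim\G^{5/2}\varepsilon,\qquad d(g^jz,g^jz')\lesssim\G^5\varepsilon\quad\text{for all }j\in\hat I .$$
\end{lemma}
\begin{proof}
The map $\zeta_{j+1}\circ g\circ\zeta_j^{-1}$ fixes $0$, its derivative at $0$ is the identity, and its second derivative is $O(\nu_j^3)$. On the ball of radius $\G^{-8}$, this map and its inverse have Lipschitz constant $1+O(\G^{-8}\nu_j^3)$. By (\ref{eq.window}), $\sum_{\hat I}\nu_j^3\lesssim\G^{15/2}$, so the product of these constants over the window is at most $2$. Consequently, if two orbits have coordinates of norm at most $\G^{-8}/2$ at some time in $\hat I$, the distance between their coordinates is at most twice as large at any other time in $\hat I$. Apply this to the pairs $(z,x_0)$ and $(z,z')$, and use $\nu_j\lesssim\G^{5/2}$.
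\end{proof}

\begin{lemma}\label{lem.away}
The set $D$ does not meet $O$.
\end{lemma}
\begin{proof}
Otherwise, by Lemma \ref{lem.linear}, all the points $x_j$ with $j\in\hat I$ are very close to $O$. So along the window there are invariant lines $F^u_j$ and $F^s_j$, with angles $\gtrsim1$, that are expanded and contracted at a uniform exponential rate. Write $u_j=u'_j+u''_j$ with $u'_j\in F^u_j$ and $u''_j\in F^s_j$. By (\ref{eq.window}), $\sum_{\hat I}|u''_j|^2\lesssim\G^{-3}$. Also $\sum_{k_-\le j\le0}|u'_j|^2\lesssim|u'_0|^2$. Since $U_0-U_{k_-}\geq\G/2$, we get $|u'_0|\gtrsim\G^{1/2}$, while $|u''_0|\lesssim\G^{-3/2}$. Symmetrically, $s_0$ has a component of length $\gtrsim\G^{1/2}$ along $F^s_0$ and a component of length $\lesssim\G^{-3/2}$ along $F^u_0$. Then $|\det(u_0,s_0)|\gtrsim\G$, which is false.
\end{proof}

\begin{proposition}\label{prop.separated}
There is $i\in\Z$ such that $x_i\in D$ and
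$$d(x_{i+j},x_{i+k})>\G^{-19}\qquad\text{for all distinct }j,k\in\hat I .$$
\end{proposition}
\begin{proof}
Suppose not. We define times $0=i_0>i_1>\cdots$ as follows. If $x_{i_l}\in D$, choose $j<k$ in $\hat I$ with $d(x_{i_l+j},x_{i_l+k})\le\G^{-19}$. Put $q_l=k-j$ and $i_{l+1}=i_l-q_l$. Since $g^kx_{i_{l+1}}=x_{i_l+j}$, Lemma \ref{lem.linear} gives
\begin{equation}\label{eq.step}
\varepsilon_l:=|\zeta_0(x_{i_{l+1}})-\zeta_0(x_{i_l})|\lesssim\G^{-33/2}.
\end{equation}
If the process never stopped, $D$ would contain an accumulation point of the backward orbit, that is, a point of $O$. By Lemma \ref{lem.away}, there is then a first $n$ with $x_{i_n}\notin D$. By (\ref{eq.step}), $x_{i_n}\in D'$.\par
Fix $l<n$, and let $j<k$ be the indices chosen at that step. For every $0\le h\le n$, both $x_{i_h}$ and $x_{i_l}$ lie in $D'$. So the first part of Lemma \ref{lem.linear} gives $d(x_{i_h+j},x_{i_h+k})\lesssim\G^{-23/2}$. The second part, applied to $z=x_{i_h}$ and $z'=x_{i_h-q_l}$, gives
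$$d(x_t,x_{t-q_l})\lesssim\G^{-13/2}\qquad\text{for }t\in i_h+\hat I .$$
The intervals $i_h+\hat I$ cover $[i_n,0]$, because $q_h\le k_+-k_-$. The time $i_l$ is at distance at least $\min\{l,n-l\}$ from the ends of this interval. Apply Lemma \ref{lem.shadow}(2) to the orbit $y_t=x_{t-q_l}$. Since $\nu_0\lesssim\G^{1/2}$, we get
$$\varepsilon_l\lesssim\G^{1/2}\exp\big(-c\,\G^{-3/2}\min\{l,n-l\}\big).$$
We use this bound when $\min\{l,n-l\}>\G^2$, and (\ref{eq.step}) otherwise. We obtain
$$|\zeta_0(x_{i_n})|\le\sum_{l<n}\varepsilon_l\lesssim\G^{-29/2}+\G^2\exp(-c\,\G^{1/2}).$$
For large $\G$ this implies $x_{i_n}\in D$, a contradiction.
\end{proof}

\subsection{Rotations along the core}
Put $M_j(\theta)=E_j^{-1}\rot_\theta E_j$, and let $F(\theta)$ be the upper left entry of $M_{j_+}(\theta)\cdots M_{j_-}(\theta)$. This is the unstable coordinate of the image of $u_{j_-}$ when a rotation by $\theta$ is inserted at each time of the core. We have $F(0)=1$.

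\begin{lemma}\label{lem.rotation}
There is $\theta_1$ with $|\theta_1|\lesssim\G^{-1}$ and $F(\theta_1)\le-c$. For $|\theta|\le|\theta_1|$, all products of consecutive matrices $M_j(\theta)$, $j\in I$, have norm $\lesssim1$.
\end{lemma}
\begin{proof}
For real $t\in[j_-,j_++1)$, let $u(t)$, $s(t)$, $E(t)$ be the values at the index $\lfloor t\rfloor$. Put $\Omega=\rot_{\pi/2}$. The matrices $M_j(\theta)$ are the solution operators, over unit intervals, of the equation $\dot\zeta=\theta E^{-1}\Omega E\zeta$. Writing $\zeta=(a,b)$ and $v=au+bs$, the equation reads
$$\dot a=-\theta\langle v,s\rangle,\qquad\dot b=\theta\langle v,u\rangle .$$
By (\ref{eq.core}), all its solution operators have norm at most $\exp(C|\theta|\G)$, also for complex $\theta$. This gives the second claim once the first is proved. By Cauchy's estimates, it also gives $|F''(\theta)|\lesssim\G^2$ for $|\theta|\lesssim\G^{-1}$.\par
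Consider the compact self-adjoint operator on $L^2([j_-,j_++1],\R^2)$ given by
$$(\mathcal Gv)(t)=s(t)\int_{j_-}^t\langle u,v\rangle+u(t)\int_t^{j_++1}\langle s,v\rangle .$$
For $v_1=u\,1_{\{t<1\}}$ and $v_2=s\,1_{\{t\geq1\}}$, we have $\langle v_2,\mathcal Gv_1\rangle=\|v_1\|^2\|v_2\|^2$. By (\ref{eq.core}), $\|\mathcal G\|\gtrsim\G$. So there are a real $\theta_0$ with $|\theta_0|\lesssim\G^{-1}$ and $v\ne0$ with $v=\theta_0\mathcal Gv$. The coordinates $(a,b)$ of $v$ solve the equation for $\theta_0$, with $b(j_-)=0$ and $a(j_++1)=0$. Hence $F(\theta_0)=0$.\par
Now let $\zeta$ be the solution with $\zeta(j_-)=(1,0)$. For $\theta=\theta_0$,
$$1=|a(j_-)-a(j_++1)|\le|\theta_0|\,\|v\|\,\|s\|\lesssim\G^{-1/2}\|v\| .$$
The matrix of the equation has trace zero, so
$$\frac d{dt}\det(\zeta,\partial_\theta\zeta)=\det(v,\Omega v)=|v|^2 .$$
Integrating, we get $-b(j_++1)F'(\theta_0)=\|v\|^2\gtrsim\G$. Since $b$ is bounded, $|F'(\theta_0)|\gtrsim\G$. In view of the bound on $F''$, we obtain $\theta_1$ by moving $\theta_0$ by a small multiple of $\G^{-1}$ in the direction in which $F$ decreases.
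\end{proof}

\subsection{The perturbation}
Let $i$ be given by Proposition \ref{prop.separated}. For $j\in\hat I$, the point $x_{i+j}$ is within $O(\G^{-23/2})$ of $x_j$, and we read it in the chart of $x_j$. Put
$$\delta=\G^{-20},\qquad a_*=\delta\,\G^{-3/5},\qquad w_*=\delta\,\G^{-4/5}.$$
Let $\mathcal Q$ be the rectangle of parameters $(\theta,w)$ with $\theta$ between $0$ and $\theta_1$, and $|w|\le w_*$.\par
Fix a smooth function $\phi:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $j\in I$, put $o_j=x_{i+j}+wu_j$. Note that $|wu_j|\lesssim\delta\,\G^{-3/10}$. By Proposition \ref{prop.separated}, the discs of radius $2\delta$ around the points $o_j$ are disjoint. On the $j$-th disc define
$$\psi_{\theta,w}(x)=o_j+\rot_{\theta\phi(|x-o_j|/\delta)}(x-o_j),$$
and let $\psi_{\theta,w}$ be the identity outside the discs. This is a smooth conservative diffeomorphism, and
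$$\|\psi_{\theta,w}-\id\|_{C^0}\lesssim\delta\,\G^{-1},\qquad\|\psi_{\theta,w}-\id\|_{C^r}\lesssim\G^{-1}\delta^{1-r}=\G^{20r-21}.$$
Since $r<21/20$, for large $\G$ all the maps $g_{\theta,w}=g\circ\psi_{\theta,w}$ lie in the neighborhood without tangencies.

\begin{lemma}\label{lem.continuation}
There is a point $y_0$ that depends continuously on $(\theta,w)\in\mathcal Q$, equals $x_0$ when $\theta=0$, and whose $g_{\theta,w}$-orbit $(y_t)$ satisfies
\begin{equation}\label{eq.tube}
d(y_t,x_t)\lesssim\delta\,\G^{1/2}\qquad\text{for all }t\in\Z .
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal Z\subset\mathcal Q\times M$ be the compact set of $(\theta,w,y_0)$ such that the orbit of $y_0$ satisfies $d(y_t,x_t)\le\G^{-2}$ for all $t$. By Lemma \ref{lem.shadow}(1), all these orbits satisfy the much stronger bound (\ref{eq.tube}), and $y_0=x_0$ when $\theta=0$.\par
For a fixed large $t_0$, such an orbit stays close to $O$ for $|t|\geq t_0$. So $y_{t_0}$ and $y_{-t_0}$ are interior to the local stable and unstable manifolds of the continuation of $O$. Thus $y_0$ is an intersection of compact stable and unstable arcs, which depend $C^1$-continuously on the parameters. By assumption the intersection is transverse, so it has a unique local continuation. The continued orbit is uniformly close to $(y_t)$, because its tails lie in the local invariant manifolds. By (\ref{eq.tube}), the continuation remains in $\mathcal Z$.\par
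Therefore the projection $\mathcal Z\to\mathcal Q$ is a local homeomorphism, and by compactness it is a covering. It has one sheet over $\theta=0$, so it is a homeomorphism.
\end{proof}

We finish by showing that such a continuous family cannot exist. For $j\in\hat I$, write
$$\xi_j=y_{i+j}-x_{i+j}=a_ju_j+b_js_j,\qquad\tilde\xi_j=\psi_{\theta,w}(y_{i+j})-x_{i+j}.$$
All the points involved are within $O(\G^{-23/2})$ of $x_j$. So (\ref{eq.tube}) gives
$$\xi_{j+1}=A_j\tilde\xi_j+O(\delta\,\G^{-11}).$$
By (\ref{eq.window}), in the coordinates $(a_j,b_j)$ these errors add up to $O(\delta\,\G^{-6})$ over the whole window.\par
At the ends of the window, (\ref{eq.window}) and (\ref{eq.tube}) give
$$|b_{k_-}|=|\det(u_{k_-},\xi_{k_-})|\lesssim\delta\,\G^{-1},\qquad|a_{k_+}|=|\det(\xi_{k_+},s_{k_+})|\lesssim\delta\,\G^{-1}.$$
Since $\delta\,\G^{1/2}=\G^{-39/2}$, Proposition \ref{prop.separated} shows that $y_{i+j}$ is outside all the discs for $j\in\hat I\setminus I$. For these indices $\tilde\xi_j=\xi_j$, so the coordinates change only by the errors. Hence
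\begin{equation}\label{eq.ends}
|b_{j_-}|+|a_{j_++1}|\lesssim\delta\,\G^{-1}.
\end{equation}
This holds however often the rest of the orbit visits the discs.\par
Consider the continuous function $\varphi(\theta,w)=a_{j_-}-w$ on $\mathcal Q$, and suppose $|\varphi(\theta,w)|\le a_*$. For $j\in I$, the vector $y_{i+j}-o_j$ has coordinates $(a_j-w,b_j)$. As long as its length is at most $\delta$, the perturbation acts on it as a rigid rotation. The coordinates at the next step are then obtained by applying $M_j(\theta)$, up to the errors above. By Lemma \ref{lem.rotation} they remain $O(a_*)$. So the length of the vector remains $O(\G^{1/2}a_*)=O(\delta\,\G^{-1/10})$, and by induction this description is valid through the whole core. Thus $a_{j_++1}-w=F(\theta)\varphi+O(\delta\,\G^{-1})$. Together with (\ref{eq.ends}), for large $\G$ this gives
\begin{equation}\label{eq.final}
|\varphi(\theta,w)|\le a_*\quad\Longrightarrow\quad|F(\theta)\varphi(\theta,w)+w|\le w_*/2 .
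\end{equation}

By (\ref{eq.final}), $\varphi$ does not vanish on the sides $w=\pm w_*$ of $\mathcal Q$. Since $\varphi(0,w)=-w$, it follows that
$$\varphi(\theta_1,w_*)<0<\varphi(\theta_1,-w_*).$$
So $\varphi$ vanishes somewhere on the side $\theta=\theta_1$. On this side $|\varphi|$ never equals $a_*$. Otherwise (\ref{eq.final}) and $F(\theta_1)\le-c$ would give $ca_*\le3w_*/2$, which is false for large $\G$. Hence $|\varphi|<a_*$ on the whole side, and (\ref{eq.final}) applies at the corner $(\theta_1,w_*)$. There $F$ and $\varphi$ are both negative, so
$$F(\theta_1)\varphi(\theta_1,w_*)+w_*>w_* .$$
This contradiction proves Theorem \ref{thm.tangency}, and completes the proof of Theorem \ref{main}. \qed

\end{document}
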